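\documentclass[a4paper]{article}

\usepackage{amsfonts,amsthm,amsmath,amssymb,enumerate}
\allowdisplaybreaks

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\tchi}{\tilde{\chi}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\begin{center}
\LARGE
\textbf{Leading constants for products of subset \\ conjugates in simple groups of Lie type}
\bigskip\bigskip
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{minipage}{110mm}
\small
\textbf{Abstract.} Let $G$ be a finite simple group of Lie type, let $A\subseteq G$ with $|A|\geq 2$, and put $L=\frac{\log|G|}{\log|A|}$. By a theorem of Lifshitz, conjectured by Liebeck, Nikolov, and Shalev, $G$ is a product of $O(L)$ conjugates of $A$.

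We show that, as $L\to\infty$, $(4+o(1))L$ conjugates are enough to obtain all of $G$, and $(2+o(1))L$ are enough to obtain almost all of $G$. For normal $A$ we obtain all of $G$ with $2L+O(1)$ factors. The constant $2$ is optimal in both statements.

We also prove the fast growth conjecture of Gill, Lifshitz, Pyber, and Szab\'o for groups of Lie type, and disprove it for alternating groups. The main ingredient is the optimal constant in the Larsen-Tiep character bound for small conjugacy classes.
\medskip

\textbf{Keywords.} Growth, conjugacy, character bounds, finite simple groups.
\medskip

\textbf{MSC2020.} 20D06, 20C33, 20F69, 20G40.
\end{minipage}
\medskip

\section{Introduction}

How many conjugates of a subset $A$ of a finite simple group $G$ must be multiplied together to obtain $G$? Counting elements shows that we need at least
\begin{equation*}
L=\frac{\log|G|}{\log|A|}
\end{equation*}
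of them. Liebeck and Shalev \cite{LS01} proved that $O(L)$ are enough when $A$ is normal, and Liebeck, Nikolov, and Shalev \cite{LNS12} conjectured the same for every $A$.

For $G$ of Lie type and rank $r$, the number of conjugates was bounded by $N(r)L$ in \cite{GPSS13}, and by $N_{\varepsilon}L^{1+\varepsilon}$ in the work of Dona \cite{Don24}, where conjugates of $A^{-1}$ are allowed too. The conjecture itself was proved by Lifshitz \cite{Lif24}, building on work of Gill, Lifshitz, Pyber, and Szab\'o \cite{GLPS24}.

\begin{theorem}[\cite{Lif24}]\label{th:lif}
There is an absolute constant $N$ such that every non-abelian finite simple group $G$ is a product of at most $NL$ conjugates of any $A\subseteq G$ with $|A|\geq 2$.
\end{theorem}

No value of $N$ is given in \cite{Lif24}. Our main result replaces it, for groups of Lie type, by small explicit leading constants that do not depend on the rank or on the field.

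\begin{theorem}\label{th:main}
For every $0<\varepsilon<1$ there is $N_{\varepsilon}$ with the following property. Let $G$ be a finite simple group of Lie type of rank $r$, and let $A\subseteq G$ with $|A|\geq 2$.
\begin{enumerate}[(a)]
\item $G$ is a product of at most $(4+\varepsilon)L+N_{\varepsilon}$ conjugates of $A$.
\item Some product of at most $(2+\varepsilon)L+N_{\varepsilon}$ conjugates of $A$ has at least $(1-\varepsilon)|G|$ elements.
\item If $A$ is normal, then $A^{k}=G$ for all $k\geq 2L+N$, where $N$ is an absolute constant.
\item If $L\geq N_{\varepsilon}r$, then $G$ is a product of at most $(1+\varepsilon)L$ conjugates of $A$.
\end{enumerate}
\end{theorem}

The leading constants in (b), (c), and (d) are optimal (Remark~\ref{re:sharp}). The best leading constant in (a) thus lies between $2$ and $4$; we expect it to be $2$, but we have not proved this. Parts (a), (b), and (d) also hold for products of different sets, the setting proposed in \cite{GPS20}: see Theorem~\ref{th:many}. There we show that $(4+\varepsilon)L$ random conjugates represent every element of $G$ about equally often, and for this stronger property the constant $4$ is optimal.

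The same method describes the growth produced by a single conjugate.

\begin{theorem}\label{th:growth}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $G$ be a finite simple group of Lie type, and let $A,B\subseteq G$ be nonempty, with $|A|\leq|G|^{\delta}$ and $|B|=|G|^{b}$. Then there is $g\in G$ such that
\begin{equation*}
|BA^{g}|\geq|B||A|^{1-\sqrt{b}-\varepsilon}.
\end{equation*}
\end{theorem}

The exponent in \cite[Thm.~1.4]{Lif24}, which has no restriction on $|A|$, is $c(1-b)$ for an unspecified $c>0$. The \textit{fast growth conjecture} of \cite{GLPS24} asks for the exponent $1-\varepsilon$ whenever $|A|,|B|\leq|G|^{\delta}$, in every non-abelian finite simple group. Theorem~\ref{th:growth} proves it for groups of Lie type, where it was known in bounded rank \cite{GLPS24} and for normal $A$ \cite{DMP24}. For alternating groups the conjecture is false (Remark~\ref{re:alt}).

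Larsen and Tiep \cite{LT24} proved a character bound of the shape below for all elements, with a small absolute constant in place of $\frac{1}{2}-\varepsilon$. We need its optimal form for small classes.

\begin{theorem}\label{th:char}
For every $\varepsilon>0$ there is $\delta>0$ such that, if $G$ is a finite simple group of Lie type, $\chi\in\Irr(G)$, and $|x^{G}|\leq|G|^{\delta}$, then
\begin{equation*}
|\chi(x)|\leq\chi(1)^{1-\left(\frac{1}{2}-\varepsilon\right)\frac{\log|x^{G}|}{\log|G|}}.
\end{equation*}
\end{theorem}

Sharp exponents for many elements, up to a factor depending on the rank, were found in \cite{BLST18}, and transvections of linear groups are studied in \cite{Hil92} \cite{GH21}. For symmetric groups, a uniform bound with optimal constant is proved in \cite{OTT25}.

\section{Strategy}

As in \cite{GLPS24} \cite{Lif24}, we choose the conjugates at random. The expected $\ell^{2}$-norm of the resulting distribution on $G$ is determined by the averages
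\begin{equation*}
\lambda_{A}(\chi)=\frac{1}{|A|^{2}}\sum_{a,b\in A}\frac{\chi(a^{-1}b)}{\chi(1)}.
\end{equation*}
Our goal is the estimate $\lambda_{A}(\chi)\leq\chi(1)^{-(1-\varepsilon)/L}$, from which the constants $2$ and $4$ can be read off. We reach it in two steps.

In \S\ref{se:class} we treat a single small class. We bound the probability that the random walk on the class returns to the identity, by following the dimension of the fixed space along the way. This gives Theorem~\ref{th:char}. The idea of deducing character bounds from random walks, with the help of \cite{GLT24}, comes from \cite{LT24}; what is new is that our estimate for the walk has the correct main term.

In \S\ref{se:set} we pass to an arbitrary small set. We sort the quotients $a^{-1}b$ by conjugacy class, as is done in \cite{Don24} \cite{GLPS24} \cite{Lif24}. Trivially, at most $|A||C|$ pairs have their quotient in a class $C$. The character bound lowers this to about $|A||C|^{1/2}$. We then use the character bound a second time, to estimate the contribution of each pair, and the two exponents $\frac{1}{2}$ cancel.

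Normal sets are handled first, in \S\ref{se:normal}, by a direct construction that the later sections do not use. The main theorem is proved in \S\ref{se:main}.

\section{Tools}

From now on $G$ is a finite simple group of Lie type and $r$ is its untwisted rank. We write $\tchi=\chi/\chi(1)$ for $\chi\in\Irr(G)$. Note that if some set satisfies $2\leq|A|\leq|G|^{\delta}$, then $|G|\geq 2^{1/\delta}$: by decreasing $\delta$ we can make $G$ as large as we like.

We begin with the known facts on class sizes and character degrees. Part (a) follows from \cite[Prop.~2.3]{GPSS13} and \cite{LS74}, part (b) is \cite[Prop.~2.1]{LSS17}, and part (c) follows from \cite[Thms.~1.1--1.2]{LS05}.

\begin{proposition}\label{pr:basic}
\begin{enumerate}[(a)]
\item Every nontrivial class of $G$ has size at least $|G|^{1/(16r)}$. Every nontrivial $\chi\in\Irr(G)$ has degree at least $|G|^{c_{0}/r}$, for an absolute $c_{0}>0$.
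\item Let $\eta>0$. If $r$ is large in terms of $\eta$, then for every $m$ there are at most $m^{\eta}$ classes of size at most $m$. In particular $|\Irr(G)|\leq|G|^{\eta}$.
\item We have $\sum_{\chi\neq 1}\chi(1)^{-2}\to 0$ as $|G|\to\infty$. For fixed $t>0$, we have $\sum_{\chi\neq 1}\chi(1)^{-t}\to 0$ as $r\to\infty$.
\end{enumerate}
\end{proposition}

Next come two character bounds, \cite[Thm.~A]{LT24} and \cite[Thm.~1.3]{GLT24}.

\begin{theorem}\label{th:lt}
There is an absolute constant $0<c\leq 1$ such that $|\tchi(x)|\leq\chi(1)^{-c\log|x^{G}|/\log|G|}$ for all $x\in G$ and $\chi\in\Irr(G)$.
\end{theorem}

\begin{theorem}\label{th:glt}
For every $\eta>0$ there is $\gamma>0$ such that, if $G$ is classical and $|C_{G}(x)|\leq|G|^{\gamma}$, then $|\chi(x)|\leq\chi(1)^{\eta}$ for all $\chi\in\Irr(G)$.
\end{theorem}

Large sets are covered by \cite[Thm.~1.3]{GLPS24}.

\begin{theorem}\label{th:large}
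For every $\delta>0$ there is $M$ such that $G$ is a product of $M$ conjugates of any $A\subseteq G$ with $|A|\geq|G|^{\delta}$.
\end{theorem}

We turn to Fourier analysis. Norms of functions are taken with respect to the counting measure, and $\mu_{A}$ is the uniform probability measure on $A$. Let $\mu$ be a probability measure on $G$, let $a,b$ be independent with law $\mu$, and let $\rho$ be a unitary representation affording $\chi\in\Irr(G)$. We define
\begin{equation*}
\lambda_{\mu}(\chi)=\E\,\tchi(a^{-1}b)=\frac{1}{\chi(1)}\Big\|\sum_{x\in G}\mu(x)\rho(x)\Big\|_{\mathrm{HS}}^{2}\in[0,1],
\end{equation*}
and we write $\lambda_{A}$ for $\lambda_{\mu_{A}}$. The last identity below is the generalized Frobenius formula of \cite{GLPS24}.

\begin{lemma}
Let $\mu,\mu'$ be probability measures on $G$, let $a,b$ be as above, and let $g$ be uniform in $G$. For every $x\in G$ and $\chi\in\Irr(G)$,
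\begin{align}
|G|\|\mu\|_{2}^{2} & =\sum_{\chi}\chi(1)^{2}\lambda_{\mu}(\chi), \label{eq:ltwo} \\
\big||G|\mu(x)-1\big| & \leq\sum_{\chi\neq 1}\chi(1)^{2}\lambda_{\mu}(\chi)^{1/2}, \label{eq:linf} \\
\Prob(a^{-1}b\in x^{G}) & =\frac{|x^{G}|}{|G|}\sum_{\chi}\chi(1)^{2}\lambda_{\mu}(\chi)\overline{\tchi(x)}, \label{eq:pairs} \\
\E\,\lambda_{\mu*(\mu')^{g}}(\chi) & =\lambda_{\mu}(\chi)\lambda_{\mu'}(\chi). \label{eq:frob}
\end{align}
\end{lemma}

\begin{proof}
Put $\rho(\mu)=\sum_{x}\mu(x)\rho(x)$. Then \eqref{eq:ltwo} is Plancherel's formula, and \eqref{eq:linf} is Cauchy-Schwarz applied to each term of $|G|\mu(x)=\sum_{\chi}\chi(1)\mathrm{tr}(\rho(\mu)\rho(x)^{-1})$. For \eqref{eq:pairs}, expand the indicator function of $x^{G}$ in characters. For \eqref{eq:frob}, the average of $\rho(g)^{-1}\rho(\mu')\rho(\mu')^{*}\rho(g)$ is the scalar $\lambda_{\mu'}(\chi)$ by Schur's lemma.
\end{proof}

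Finally, we fix notation for classical groups; see \cite{KL90} for the standard facts. Let $V$ be a space of dimension $n\geq 100$ over a field $F$ of order $q$, so that $q$ is a square in the unitary case. Either $V$ has no form (the \textit{linear case}), or it has a nondegenerate hermitian or alternating form $\beta$, or it has a quadratic form $Q$ with nondegenerate polar form $\beta$. Let $I=I(V)$ be the full isometry group, and let $S=S(V)$ be $\mathrm{SL}(V)$, $\mathrm{SU}(V)$, $\mathrm{Sp}(V)$, or $\Omega(V)$. Then $I/S$ is abelian and $|Z(S)|\leq q$. Every $G$ of large rank has the form $S/Z(S)$. With $\kappa=2$ in the linear case and $\kappa=1$ otherwise, we have
\begin{equation}\label{eq:order}
\left|\log_{q}|G|-\tfrac{1}{2}\kappa n^{2}\right|\leq n.
\end{equation}

For $x\in I$ put $\rk x=\rank(1-x)$. When there is a form, $\ker(1-x)=((1-x)V)^{\perp}$. The \textit{support} of $x$ is $\nu(x)=\min_{\alpha\in F}\rank(x-\alpha)$, and the support of an element of $G$ is that of any lift. A subspace of dimension larger than $\frac{n}{2}$ is not totally isotropic, so if $\nu(x)<\frac{n}{2}$ then $x$ is a scalar multiple of some $h\in I$ with $\rk h=\nu(x)$.

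\begin{lemma}\label{le:count}
\begin{enumerate}[(a)]
\item Consider a tuple made of $e$ independent vectors of $V$ and $e'$ independent vectors of $V^{*}$, where $e'=0$ outside the linear case. If $d=e+e'\leq\frac{n}{4}$, its $S$-orbit has size at least $q^{dn-3d^{2}}$.
\item There are at most $q^{\kappa ns+s^{2}}$ elements $h\in I$ with $\rk h\leq s$.
\item For $x\in I$ we have $|x^{S}|\geq q^{n\nu(x)/100}$. If $n\geq 1000$, a class of $G$ of support $s$ has size at least $|G|^{s/(200n)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $d\geq 1$. Suppose that there is a form. By \cite[Lemma~2.4]{LT24}, if $U$ is a subspace of dimension $i\leq\frac{n-3}{2}$, then the pointwise stabilizer of $U$ has orbits of size at least $q^{n-i-2}$ on $V\setminus U$. In odd characteristic this is stated for $\mathrm{SO}$ instead of $\Omega$, which costs a factor $2$ in total. Our orbit therefore has size at least $\frac{1}{2}\prod_{i<d}q^{n-i-2}\geq q^{dn-3d^{2}}$.

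In the linear case, let $U$ be the span of the vectors $v_{j}$, and view the covectors as a surjection $\varphi:V\to F^{e'}$. Write $V=U\oplus X\oplus Y$, where $X$ is a complement of $U\cap\ker\varphi$ in $\ker\varphi$, and $\varphi$ maps $Y$ isomorphically onto a prescribed complement of $\varphi(U)$. This shows that the $\mathrm{GL}(V)$-orbit of the tuple is determined by the values $\varphi(v_{j})$, for any $e,e'$. That orbit has size at least $q^{e(n-1)+e'(n-e-1)}$, and passing to $S$ costs a factor at most $q$.

(b) In the linear case $1-h$ is the product of an $n\times s$ and an $s\times n$ matrix. Otherwise $1-h$ is determined by its image $M$, which is spanned by $s$ vectors, and by a linear map $V/M^{\perp}\to M$.

(c) Take a maximal sequence $v_{1},\ldots,v_{m}$ such that the $2m$ vectors $v_{i},xv_{i}$ are independent. Let $W$ be their span, and let $W'$ be a complement. By maximality $xv\in Fv+W$ for all $v\in W'$, so $(x-\alpha)W'\subseteq W$ for some $\alpha\in F$. Hence $\nu(x)\leq 4m$, and $e=\min\{m,\lfloor n/24\rfloor\}$ is at least $\nu(x)/48$. Every tuple in the $S$-orbit of $(v_{i},xv_{i})_{i\leq e}$ has the form $(u_{i},x'u_{i})_{i\leq e}$ with $x'\in x^{S}$. By (a) we get $q^{en}|x^{S}|\geq q^{2en-12e^{2}}$, so $|x^{S}|\geq q^{en/2}$. The last claim follows from $|Z(S)|\leq q$ and $|G|\leq q^{n^{2}}$.
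\end{proof}

\section{The case of normal sets}\label{se:normal}

We show here that a class of support $s$ covers $G$ in $\frac{n}{s}+O(1)$ steps. The plan is to split conjugates of a fixed $h$ off an arbitrary $y\in I$, lowering $\rk y$ by the full amount $\rk h$ each time. It turns out that, if this can be done once, it can be done in a way that leaves it possible again.

To treat all types together, we regard $\mathrm{GL}(V)$ as a unitary group. If $V$ has a form, put $K=F$ and $\cV=V$. In the linear case let $K=F\oplus F$, with the involution that swaps the summands, and let $\cV=V\oplus V^{*}$ with $\beta((v,\varphi),(v',\varphi'))=(\varphi'(v),\varphi(v'))$. In every case $I$ is the isometry group of the $K$-module $\cV$, the form $\beta$ is linear in the first variable, and $\beta(u,v)=\pm\overline{\beta(v,u)}$ with a fixed sign. In this section \textit{subspace} means free $K$-submodule, and \textit{dimension} means rank over $K$. We use three standard facts.
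\begin{enumerate}[(F1)]
\item An isometry between two subspaces of a nondegenerate space extends to the whole space (Witt's theorem).
\item Any $d$ vectors lie in a nondegenerate subspace of dimension at most $2d$.
\item If $U\subseteq\cV$ is nondegenerate of dimension at least $100$, then $I=I(U)S$ and $I(U)\cap S=S(U)$.
\end{enumerate}
In the linear case (F1) was shown in the proof of Lemma~\ref{le:count}(a). For (F2) in that case, let the vectors generate $U\oplus U'$. Choose a complement $X$ of $U\cap\mathrm{Ann}(U')$ in $\mathrm{Ann}(U')$ and a complement $Y\supseteq U$ of $X$ in $V$, and take $Y\oplus\mathrm{Ann}(X)$.

The \textit{Wall form} \cite{Wal63} of $y\in I$ is the nondegenerate sesquilinear form on $M_{y}=(1-y)\cV$ given by
\begin{equation*}
\omega_{y}((1-y)v,u)=\beta(v,u) \ \ \ \ \ (v\in\cV,\ u\in M_{y}).
\end{equation*}
The pair $(M_{y},\omega_{y})$ determines $y$, and $\dim M_{y}=\rk y$. Expanding the definition, for $u,u'\in M_{y}$ we find
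\begin{align}\label{eq:wall}
\beta(u,u') & =\omega_{y}(u,u')\pm\overline{\omega_{y}(u',u)}, & Q(u) & =\omega_{y}(u,u),
\end{align}
the second identity applying in the orthogonal case. The next lemma is classical; we prove it so as to cover our conventions.

\begin{lemma}\label{le:wall}
Let $y\in I$ and $\omega=\omega_{y}$.
\begin{enumerate}[(a)]
\item Let $W\subseteq M_{y}$ be a subspace on which $\omega$ is nondegenerate, and let $W^{\circ}=\{u\in M_{y}:\omega(u,W)=0\}$. Then $y=y'z$, where $z,y'\in I$ have as Wall forms the restrictions of $\omega$ to $W$ and $W^{\circ}$ respectively.
\item If $n\geq 200$ and $\rk y\leq\frac{n}{4}$, every element of $I$ whose Wall form is isometric to $\omega$ is $S$-conjugate to $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $M_{y}=W\oplus W^{\circ}$. For $v\in\cV$ write $(1-y)v=u+u^{\circ}$ accordingly, and define $zv=v-u$. Then $\omega(u,w)=\beta(v,w)$ for all $w\in W$. By \eqref{eq:wall} this implies that $z$ is an isometry, and its Wall form is $\omega|_{W}$. For $y'=yz^{-1}$ we have $(1-y')zv=u^{\circ}$, so $M_{y'}=W^{\circ}$. For $w\in W^{\circ}$, \eqref{eq:wall} gives $\beta(u,w)=\omega(u,w)$, and therefore
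\begin{equation*}
\omega_{y'}(u^{\circ},w)=\beta(v-u,w)=\omega(u+u^{\circ},w)-\omega(u,w)=\omega(u^{\circ},w).
\end{equation*}

(b) By \eqref{eq:wall} and (F1) the two elements are conjugate in $I$. By (F2), $y\in I(U)$ for a nondegenerate $U$ of dimension at most $\frac{n}{2}$. The group $I(U^{\perp})$ centralizes $y$, and we conclude by (F3).
\end{proof}

We now turn one copy of a form into two copies in triangular position.

\begin{lemma}\label{le:double}
Let $\omega$ be a nondegenerate sesquilinear form on a space $M$ of dimension larger than $48s$, and let $W_{0}\subseteq M$ be a nondegenerate subspace of dimension $s\geq 1$. Then there are subspaces $W,W'\subseteq M$, both isometric to $W_{0}$, with $\omega(W',W)=0$.
\end{lemma}

\begin{proof}
Let $w_{1},\ldots,w_{s}$ be a basis of $W_{0}$. Call $u,v$ orthogonal if $\omega(u,v)=\omega(v,u)=0$, and call $v$ isotropic if $\omega(v,v)=0$. Let $\iota$ be a primitive idempotent of $K$. We claim that, given at most $5s$ vectors, there are isotropic $e,f$ orthogonal to all of them with $\omega(f,e)=\iota$.

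The vectors orthogonal to the given ones form a submodule $M_{1}$ of index at most $|K|^{10s}$. Over the prime field $\mathbb{F}_{p}$, the condition $\omega(v,v)=0$ is a system of $[K:\mathbb{F}_{p}]$ quadratic equations. Warning's theorem \cite{War35} says that a solvable system whose degrees add up to $D$ is satisfied by a proportion at least $p^{-D}$ of all points. So $M_{1}$ has at least $|M_{1}||K|^{-2}$ isotropic vectors, and they generate a submodule $M_{2}$ whose codimension in $M$ over $F$ is at most $2(10s+2)\leq 24s$. The pairing $\iota\omega$, with values in $\iota K\cong F$, has rank $\dim M>48s$, so it does not vanish on $M_{2}\times M_{2}$. Thus $\iota\omega(f,e)\neq 0$ for some isotropic $e,f\in M_{1}$. Multiplying $f$ by a suitable element of $\iota K$ proves the claim.

Apply the claim $s$ times for each $\iota$, making each new pair orthogonal to the $w_{i}$ and to the earlier pairs. If $K=F\oplus F$, add up the $i$-th pairs obtained for the two idempotents. We get $e_{1},f_{1},\ldots,e_{s},f_{s}$ orthogonal to $W_{0}$, with $\omega(e_{i},e_{j})=\omega(f_{i},f_{j})=0$ and $\omega(f_{i},e_{j})=\delta_{ij}$. Put
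\begin{align*}
u_{i} & =w_{i}+e_{i}, & u'_{i} & =w_{i}-\sum_{j}\omega(w_{i},w_{j})f_{j}.
\end{align*}
Both families have the same invertible Gram matrix as the $w_{i}$, and $\omega(u'_{i},u_{j})=0$ for all $i,j$. Let $W,W'$ be their spans.
\end{proof}

\begin{proposition}\label{pr:normal}
There is an absolute constant $N_{0}$ such that, if $C$ is a class of $G=S/Z(S)$ of support $1\leq s\leq\frac{n}{1000}$, then $C^{k}=G$ for all $k\geq\frac{n}{s}+N_{0}$.
\end{proposition}

\begin{proof}
A lift to $S$ of an element of $C$ is a scalar multiple of some $h\in I$ with $\rk h=s$. It is enough to write every $t\in h^{k}S$ as a product of $k$ elements of $h^{S}$.

By (F2), $h\in I(U_{0})$ for a nondegenerate $U_{0}$ of dimension at most $2s$, and $U_{0}+tU_{0}$ lies in a nondegenerate subspace of dimension at most $8s$. Applying (F1) there, we find $u\in I$ with $\rk u\leq 8s$ such that $ut$ fixes $U_{0}$ pointwise. The Wall form of $y=hut$ is the orthogonal sum of those of $h$ and $ut$, so it contains a copy of $\omega_{h}$.

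If $\rk y>48s$, apply Lemma~\ref{le:double} to this copy, and then Lemma~\ref{le:wall} to $W$. We get $y=y'h_{1}$ with $h_{1}\in h^{S}$ and $\rk y'=\rk y-s$. Since $W'\subseteq W^{\circ}$, the Wall form of $y'$ again contains a copy of $\omega_{h}$. We repeat this until the rank is at most $48s$. Multiplying by $u^{-1}h^{-1}$, we obtain
\begin{align*}
t & =zh_{m}\cdots h_{1} \ \ (h_{i}\in h^{S}), & m & \leq\frac{n}{s}, & \rk z & \leq 57s.
\end{align*}

Choose a nondegenerate $U\supseteq M_{h}+M_{z}$ with $116s\leq\dim U\leq 118s$, and put $H=S(U)$ and $D=h^{H}$. Since $I/S$ is abelian, (F3) gives $z\in h^{k-m}H$. It remains to prove that $D^{j}=h^{j}H$ for all $j\geq N_{0}$.

By Lemma~\ref{le:count}(c), the image of $h^{-1}D$ in $H/Z(H)$ has at least $q^{1.16s^{2}-1}\geq|H|^{10^{-5}}$ elements. By Theorem~\ref{th:large}, a product of $M$ conjugates of $h^{-1}D$ under $H$ maps onto $H/Z(H)$, for an absolute $M$. As $D$ is normalized by $H$ and by $h$, this product is a translate of $D^{M}$. So $X=h^{-M}D^{M}\subseteq H$ has size at least $|H|/q$. The least degree $d$ of a nontrivial irreducible character of $H$ exceeds $q^{3}$ by \cite{LS74}, and every $X\subseteq H$ with $|X|^{3}>|H|^{3}/d$ satisfies $X^{3}=H$ by Gowers's trick \cite{Gow08} \cite{NP11}. Hence $D^{3M}=h^{3M}H$, and we can take $N_{0}=3M$.
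\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(c)]
Suppose that $r$ is bounded, or that $A$ has an element of support larger than $\frac{n}{1000}$. By Proposition~\ref{pr:basic}(a) or Lemma~\ref{le:count}(c), $|A|$ is at least a fixed power of $|G|$, and Theorem~\ref{th:large} applies. Otherwise, let $s$ be the largest support of an element of $A$. By Lemma~\ref{le:count}(b) and \eqref{eq:order},
\begin{equation*}
2L\geq\frac{\kappa n^{2}-2n}{\kappa ns+s^{2}}\geq\frac{n}{s}\left(1-\frac{2}{n}\right)\left(1-\frac{s}{n}\right)\geq\frac{n}{s}-3,
\end{equation*}
and we apply Proposition~\ref{pr:normal}.
\end{proof}

\section{Characters on small classes}\label{se:class}

Multiplication by a random conjugate of $h$ tends to lower the dimension of the fixed space by $\rk h$. We first bound the probability of each deviation from this behaviour.

\begin{lemma}\label{le:step}
Let $w,h\in I$ with $1\leq s=\rk h\leq\frac{n}{8}$, and let $g$ be uniform in $S$. Put $y=\dim\ker(1-w)$ and $y'=\dim\ker(1-wh^{g})$. Then $|y'-y|\leq s$, and for $0\leq d\leq 2s$ we have
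\begin{equation*}
\Prob(y'=y-s+d)\leq q^{-\frac{1}{2}\kappa dy+15s^{2}}.
\end{equation*}
\end{lemma}

\begin{proof}
The maps $X=1-w$ and $Y=(h^{g})^{-1}-1$ have ranks $n-y$ and $s$, and $X+Y=(1-wh^{g})(h^{g})^{-1}$ has rank $n-y'$. This gives the first claim.

Let $e$ be the dimension of the intersection of the images of $X$ and $Y$, and let $e'$ be the same quantity for their transposes. Take factorizations $X=X_{1}X_{2}$ and $Y=Y_{1}Y_{2}$ of full rank. Sylvester's inequality for $X+Y=(X_{1}\ Y_{1})\binom{X_{2}}{Y_{2}}$ gives the known bound \cite{MS74}
\begin{equation*}
\rank(X+Y)\geq\rank X+\rank Y-e-e'.
\end{equation*}
Hence $y'=y-s+d$ implies $e+e'\geq d$.

In the linear case it follows that $g^{-1}$ sends some $e_{1}$ independent vectors of $\mathrm{Im}(h^{-1}-1)$ into $\mathrm{Im}\,X$, and some $e_{2}$ independent vectors of $\mathrm{Im}(h^{-1}-1)^{T}$ into $\mathrm{Im}\,X^{T}$, where $e_{1}+e_{2}=d$. There are at most $(s+1)q^{ds}\leq q^{3s^{2}}$ such tuples. By Lemma~\ref{le:count}(a), for each of them the probability is at most $q^{d(n-y)}/q^{dn-3d^{2}}\leq q^{-dy+12s^{2}}$.

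If there is a form, then $\ker X=(\mathrm{Im}\,X)^{\perp}$ and $\ker Y=(\mathrm{Im}\,Y)^{\perp}$, so $e=e'\geq\lceil d/2\rceil$. The same argument with $\lceil d/2\rceil\leq s$ vectors gives the bound $q^{-dy/2+4s^{2}}$.
\end{proof}

A walk that returns to the identity has to accumulate many deviations, and their total cost can be computed by summation by parts.

\begin{proposition}\label{pr:return}
Let $C$ be a class of $G=S/Z(S)$ of support $1\leq s\leq\frac{n}{8}$. For every $m\geq 1$,
\begin{equation*}
\|\mu_{C}^{*m}\|_{2}^{2}\leq q^{-\frac{1}{2}\kappa(2mns-m^{2}s^{2})+36ms^{2}}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $h\in I$ with $\rk h=s$ be a scalar multiple of a lift of an element of $C$. Let $h_{1},\ldots,h_{2m}$ be independent, with $h_{i}$ uniform in $h^{S}$ for $i\leq m$ and in $(h^{-1})^{S}$ for $i>m$. Put $w_{i}=h_{1}\cdots h_{i}$. The squared norm of the law of $w_{m}$ is $\Prob(w_{2m}=1)$. Multiplication by a scalar preserves this quantity, and projection to $G$ multiplies it by at most $|Z(S)|$. Thus $\|\mu_{C}^{*m}\|_{2}^{2}\leq q\,\Prob(w_{2m}=1)$.

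Put $y_{i}=\dim\ker(1-w_{i})$ and $d_{i}=y_{i}-y_{i-1}+s$. If $w_{2m}=1$, then $y_{0}=y_{2m}=n$, and so $y_{i}\geq n-s\min\{i,2m-i\}$. Therefore
\begin{align*}
\sum_{i=1}^{2m}d_{i}y_{i-1} & =s\sum_{i=0}^{2m-1}y_{i}+\frac{y_{2m}^{2}-y_{0}^{2}}{2}-\frac{1}{2}\sum_{i=1}^{2m}(y_{i}-y_{i-1})^{2} \\
& \geq 2mns-m^{2}s^{2}-ms^{2}.
\end{align*}
We apply Lemma~\ref{le:step} at each step, conditionally on the earlier steps. Each sequence $(y_{i})$ with $y_{2m}=n$ then has probability at most $q^{-\frac{1}{2}\kappa(2mns-m^{2}s^{2})+31ms^{2}}$. The number of possible sequences is at most $(2s+1)^{2m}\leq q^{4ms^{2}}$.
\end{proof}

We measure the degree of $\chi\in\Irr(G)$ by the number $\ell(\chi)\in[0,1]$ defined by
\begin{equation*}
\chi(1)^{2}=|G|^{1-(1-\ell(\chi))^{2}}.
\end{equation*}
Since $\chi(1)=|G|^{\ell(\chi)(1-\ell(\chi)/2)}$, we have
\begin{equation}\label{eq:ell}
|G|^{\ell(\chi)/2}\leq\chi(1)\leq|G|^{\ell(\chi)}.
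\end{equation}
So the next result implies Theorem~\ref{th:char}. For the largest characters its exponent is twice as good, which will matter in \S\ref{se:set}.

\begin{theorem}\label{th:charell}
For every $0<\varepsilon<1$ there is $\delta>0$ such that, if $|x^{G}|\leq|G|^{\delta}$, then
\begin{equation*}
|\tchi(x)|\leq|x^{G}|^{-\frac{1}{2}(1-\varepsilon)\ell(\chi)} \ \ \ \ \ \text{for all $\chi\in\Irr(G)$.}
\end{equation*}
\end{theorem}

\begin{proof}
Assume that $x\neq 1$ and $\chi\neq 1$, and put $C=x^{G}$ and $\ell=\ell(\chi)$. By Proposition~\ref{pr:basic}(a) we have $r\geq\frac{1}{16\delta}$, so $G$ is classical and $n$ is as large as we like. Let $s$ be the support of $x$ and put $\sigma=\frac{s}{n}$. Then $\frac{1}{n}\leq\sigma\leq 200\delta$ by Lemma~\ref{le:count}(c). The implied constants below are absolute.

By \eqref{eq:order} and Lemma~\ref{le:count}(b), $|C|\leq|G|^{2\sigma(1+O(\sigma))}$. It is therefore enough to prove
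\begin{equation}\label{eq:target}
|\tchi(x)|\leq|G|^{-(1-\varepsilon/2)\sigma\ell}.
\end{equation}
If $t=m\sigma\leq 3$, then \eqref{eq:ltwo}, \eqref{eq:order}, and Proposition~\ref{pr:return} give
\begin{equation}\label{eq:moment}
\chi(1)^{2}|\tchi(x)|^{2m}\leq|G|\|\mu_{C}^{*m}\|_{2}^{2}\leq|G|^{(1-t)^{2}+O(\sigma)}.
\end{equation}
Put $\eta=\frac{\varepsilon}{10}$, and let $\gamma\leq\eta$ be as in Theorem~\ref{th:glt}.

Suppose first that $\ell\geq\frac{\gamma}{3}$. Choose $m$ so that $\sqrt{\sigma}\leq t-(1-\ell)\leq 2\sqrt{\sigma}$. By \eqref{eq:moment},
\begin{align*}
2m\log_{|G|}|\tchi(x)| & \leq(1-t)^{2}-2\ell+\ell^{2}+O(\sigma) \\
& =(1-\ell-t)^{2}-2t\ell+O(\sigma)=-2t\ell+O(\sigma).
\end{align*}
Dividing by $2m=2t/\sigma$ and using $t\geq\sqrt{\sigma}$, we get $\log_{|G|}|\tchi(x)|\leq-\sigma(\ell-O(\sqrt{\sigma}))$. This gives \eqref{eq:target} for small $\delta$.

Suppose now that $\ell<\frac{\gamma}{3}$, and take $m=\lceil 1/\sigma\rceil$. Let $T$ be the set of elements whose centralizer is larger than $|G|^{\gamma}$. By Proposition~\ref{pr:basic}(b), $|T|\leq|\Irr(G)||G|^{1-\gamma}\leq|G|^{1-5\gamma/6}$. For small $\delta$, Cauchy-Schwarz, \eqref{eq:moment}, and \eqref{eq:ell} give
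\begin{equation*}
\mu_{C}^{*m}(T)\leq|G|^{-5\gamma/12+O(\sigma)}\leq|G|^{-\gamma/3}\leq\chi(1)^{-1}.
\end{equation*}
The mean of $\tchi$ under $\mu_{C}^{*m}$ is $\tchi(x)^{m}$. We use Theorem~\ref{th:glt} outside $T$, and the fact that $\chi(1)$ is large by Proposition~\ref{pr:basic}(c), to obtain
\begin{equation*}
|\tchi(x)|^{m}\leq\chi(1)^{\eta-1}+\chi(1)^{-1}\leq\chi(1)^{2\eta-1}\leq|G|^{-(1-2\eta)(1-\eta)\ell}.
\end{equation*}
Since $\frac{1}{m}\geq(1-\eta)\sigma$, we have \eqref{eq:target} in this case too.
\end{proof}

\section{Characters on small sets}\label{se:set}

In this section $A\subseteq G$ is nonempty, and $a,b$ are independent and uniform in $A$. We first show that $a^{-1}b$ cannot concentrate on a small class.

\begin{lemma}\label{le:pairs}
For every $0<\eta<1$ there is $\delta_{0}>0$ such that, if $C$ is a nontrivial class and $|A|,|C|\leq|G|^{\delta_{0}}$, then
\begin{equation*}
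\Prob(a^{-1}b\in C)\leq\frac{2|C|^{\frac{1}{2}+\eta}}{|A|}.
\end{equation*}
\end{lemma}

\begin{proof}
We split the sum in \eqref{eq:pairs}. If $\ell(\chi)\geq 1-\eta$, Theorem~\ref{th:charell} gives $|\tchi|\leq|C|^{-(1-\eta)^{2}/2}\leq|C|^{\eta-\frac{1}{2}}$ on $C$. By \eqref{eq:ltwo}, these characters contribute at most $|C|^{\frac{1}{2}+\eta}/|A|$.

The other characters have $\chi(1)^{2}\leq|G|^{1-\eta^{2}}$. As $r\geq\frac{1}{16\delta_{0}}$, we may assume that there are at most $|G|^{\eta^{2}/2}$ of them. They contribute at most $|C||G|^{-\eta^{2}/2}$, which is at most $1/|A|$ when $\delta_{0}\leq\eta^{2}/4$.
\end{proof}

The estimate announced in \S 2 follows from the next result and \eqref{eq:ell}. There is no constant factor in it, so it is useful even when $|A|=2$.

\begin{proposition}\label{pr:fourier}
For every $0<\varepsilon<1$ there is $\delta>0$ such that, if $|A|\leq|G|^{\delta}$, then
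\begin{equation*}
\lambda_{A}(\chi)\leq|A|^{-(1-\varepsilon)\ell(\chi)} \ \ \ \ \ \text{for all $\chi\in\Irr(G)$.}
\end{equation*}
\end{proposition}

\begin{proof}
Assume that $|A|\geq 2$, and put $\eta=\frac{\varepsilon}{6}$. Choose $\delta_{0}$ so that Theorem~\ref{th:charell} and Lemma~\ref{le:pairs} hold with parameter $\eta$, and so that Proposition~\ref{pr:basic}(b) holds with parameter $\frac{\eta}{4}$ for $r\geq\frac{1}{16\delta_{0}}$. Call a class small if its size is at most $|G|^{\delta_{0}}$. With $c$ as in Theorem~\ref{th:lt}, define
\begin{equation*}
f(x)=\begin{cases} |x^{G}|^{-\frac{1}{2}(1-\eta)} & \text{if $x^{G}$ is small,} \\ |G|^{-\frac{1}{2}c\delta_{0}} & \text{otherwise.} \end{cases}
\end{equation*}
By Theorems~\ref{th:charell} and~\ref{th:lt} and by \eqref{eq:ell}, we have $|\tchi(x)|\leq f(x)^{\ell(\chi)}$ for all $x$ and $\chi$. Jensen's inequality gives $\lambda_{A}(\chi)\leq(\E f(a^{-1}b))^{\ell(\chi)}$, so it is enough to show that $|A|^{1-\varepsilon}\,\E f(a^{-1}b)\leq 1$.

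Take $\delta\leq\delta_{0}$. For a small nontrivial class $C$, Lemma~\ref{le:pairs} gives
\begin{equation*}
\Prob(a^{-1}b\in C)\leq\Prob(a^{-1}b\in C)^{1-\varepsilon}\leq 2|C|^{\frac{1}{2}-2\eta}|A|^{\varepsilon-1}.
\end{equation*}
List the small nontrivial classes $C_{1},C_{2},\ldots$ by increasing size. Separating the identity, the $C_{i}$, and the remaining classes, we get
\begin{equation*}
|A|^{1-\varepsilon}\,\E f(a^{-1}b)\leq 2^{-\varepsilon}+2\sum_{i}|C_{i}|^{-\eta}+|G|^{\delta-\frac{1}{2}c\delta_{0}}.
\end{equation*}
If the list is nonempty then $r\geq\frac{1}{16\delta_{0}}$, so $|C_{i}|\geq i^{4/\eta}$ and the sum is at most $|C_{1}|^{-\eta/2}\sum_{i}i^{-2}$. Moreover $|C_{1}|!\geq|G|\geq 2^{1/\delta}$, because $G$ acts faithfully on $C_{1}$. The last two terms therefore tend to $0$ with $\delta$, uniformly in $G$ and $A$.
\end{proof}

For much smaller sets we need a variant, for which Theorem~\ref{th:lt} suffices. Put $u(\chi)=\min\{1,8\log_{|G|}\chi(1)\}$.

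\begin{lemma}\label{le:tiny}
For every $0<\varepsilon<1$ there is $\delta>0$ such that, if $|A|\leq|G|^{\delta/r}$, then $\lambda_{A}(\chi)\leq|A|^{-(1-\varepsilon)u(\chi)}$ for all $\chi\in\Irr(G)$.
\end{lemma}

\begin{proof}
Assume that $|A|\geq 2$, and put $R=\frac{c}{128\delta}$. For $x\neq 1$, Theorem~\ref{th:lt} and Proposition~\ref{pr:basic}(a) give
\begin{equation}\label{eq:uniform}
|\tchi(x)|\leq\chi(1)^{-c/(16r)},
\end{equation}
which is at most $|A|^{-Ru(\chi)}$. By Jensen's inequality $\lambda_{A}(\chi)\leq(|A|^{-1}+|A|^{-R})^{u(\chi)}$. This is enough as soon as $2^{-\varepsilon}+2^{1-R}\leq 1$.
\end{proof}

\section{The main theorem}\label{se:main}

We prove a more general statement, in which the sets may differ from each other.

\begin{theorem}\label{th:many}
For every $0<\varepsilon<1$ there is $\delta>0$ with the following property. Let $G$ be a finite simple group of Lie type of rank $r$, and let $A_{1},\ldots,A_{k}\subseteq G$ be nonempty sets of size at most $|G|^{\delta}$. Let $g_{1},\ldots,g_{k}$ be independent and uniform in $G$, and put $\mu=\mu_{A_{1}^{g_{1}}}*\cdots*\mu_{A_{k}^{g_{k}}}$.
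\begin{enumerate}[(a)]
\item If $\prod_{i}|A_{i}|\geq|G|^{4+\varepsilon}$, then $\E\max_{x}\big||G|\mu(x)-1\big|\leq\varepsilon$.
\item If $\prod_{i}|A_{i}|\geq|G|^{2+\varepsilon}$, then $\E\,|G|\|\mu\|_{2}^{2}\leq 1+\varepsilon$.
\item If $\prod_{i}|A_{i}|\geq|G|^{1+\varepsilon}$ and $|A_{i}|\leq|G|^{\delta/r}$ for all $i$, then $A_{1}^{g_{1}}\cdots A_{k}^{g_{k}}=G$ for some choice of the $g_{i}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with (a) and (b), putting $\theta=\frac{1}{2}$ in the first case and $\theta=1$ in the second. By \eqref{eq:frob}, the mean of $\lambda_{\mu}(\chi)$ is $\Lambda(\chi)=\prod_{i}\lambda_{A_{i}}(\chi)$. By \eqref{eq:ltwo}, \eqref{eq:linf}, and Jensen's inequality, it is enough to prove
\begin{equation}\label{eq:sum}
\sum_{\chi\neq 1}\chi(1)^{2}\Lambda(\chi)^{\theta}\leq\varepsilon.
\end{equation}
In both cases $\prod_{i}|A_{i}|^{\theta(1-\varepsilon/10)}\geq|G|^{2+\varepsilon/4}$. Proposition~\ref{pr:fourier} with parameter $\frac{\varepsilon}{10}$ and \eqref{eq:ell} give
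\begin{equation*}
\Lambda(\chi)^{\theta}\leq|G|^{-(2+\varepsilon/4)\ell(\chi)}\leq\chi(1)^{-2-\varepsilon/4}.
\end{equation*}
By Proposition~\ref{pr:basic}(c), \eqref{eq:sum} holds when $r$ exceeds some $r_{0}(\varepsilon)$. For $r\leq r_{0}(\varepsilon)$ we decrease $\delta$ so that Lemma~\ref{le:tiny} applies with parameter $\frac{\varepsilon}{10}$. Then $\Lambda(\chi)^{\theta}\leq|G|^{-2u(\chi)}\leq|G|^{-2}+\chi(1)^{-16}$, and \eqref{eq:sum} follows from Proposition~\ref{pr:basic}(c) because $G$ is large.

We prove (c) in two stages. Let $j$ be least with $\prod_{i\leq j}|A_{i}|\geq|G|^{1+\varepsilon/2}$, and now form $\mu$ and $\Lambda$ from the first $j$ sets only. Lemma~\ref{le:tiny} with parameter $\frac{\varepsilon}{10}$ gives $\Lambda(\chi)\leq|G|^{-(1+\varepsilon/4)u(\chi)}$. Split the Fourier expansion as $|G|\mu=1+f_{1}+f_{2}$, where $f_{1}$ collects the characters with $1<\chi(1)\leq|G|^{1/8}$. As in \eqref{eq:linf} and \eqref{eq:ltwo},
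\begin{align*}
\E\|f_{1}\|_{\infty} & \leq\sum_{\chi\neq 1}\chi(1)^{-2}\leq\frac{1}{8}, & \E\|f_{2}\|_{2}^{2} & \leq|G|^{1-\varepsilon/4}.
\end{align*}
By Markov's inequality we can fix $g_{1},\ldots,g_{j}$ with $\|f_{1}\|_{\infty}\leq\frac{1}{2}$ and $\|f_{2}\|_{2}^{2}\leq 4|G|^{1-\varepsilon/4}$. Wherever $\mu$ vanishes we have $|f_{2}|\geq\frac{1}{2}$. So the complement of $A_{1}^{g_{1}}\cdots A_{j}^{g_{j}}$ has size at most $16|G|^{1-\varepsilon/4}\leq|G|^{1-\eta}$, where $\eta=\frac{\varepsilon}{5}$.

In the second stage we use the other sets to shrink the complement. Let $D$ be any nonempty set with $|D|\leq|G|^{1-\eta}$, let $x\neq 1$, and let $g$ be uniform in $G$. By \eqref{eq:pairs},
\begin{equation*}
\E|D\cap Dx^{g}|=\frac{|D|^{2}}{|G|}\sum_{\chi}\chi(1)^{2}\lambda_{D}(\chi)\overline{\tchi(x)}.
\end{equation*}
By \eqref{eq:uniform} and \eqref{eq:ltwo}, the characters of degree larger than $|G|^{\eta/8}$ contribute at most $|D||G|^{-c\eta/(128r)}$. The others satisfy $\sum\chi(1)^{2}\leq|G|^{\eta/2}\sum\chi(1)^{-2}\leq 2|G|^{\eta/2}$, so they contribute at most $2|D||G|^{-\eta/2}$. Since $|G|^{1/r}\geq 2^{1/\delta}$ is large, some $g$ satisfies
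\begin{equation*}
|D\cap Dx^{g}|\leq|D||G|^{-c\eta/(200r)}.
\end{equation*}
If $D$ is the complement of a set $P$ and $a\neq b$ lie in $A_{i}$, the complement of $PA_{i}^{g}$ lies in $Da^{g}\cap Db^{g}$, which has the same size as $D\cap D(ba^{-1})^{g}$. Singletons do not change the size of the complement. Thus $\lceil 200r/(c\eta)\rceil$ further sets of size at least $2$ make the complement empty. As $\prod_{i>j}|A_{i}|\geq|G|^{\varepsilon/4}$, there are at least $\frac{\varepsilon r}{4\delta}$ such sets, which is enough for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Part (c) was proved in \S\ref{se:normal}. Let $\delta$ be as in Theorem~\ref{th:many}. If $|A|>|G|^{\delta}$, then (a) and (b) follow from Theorem~\ref{th:large}. Otherwise take $A_{i}=A$ for all $i$. For $k=\lceil(4+\varepsilon)L\rceil$, some choice of the $g_{i}$ makes $\mu$ positive everywhere, which gives (a). For $k=\lceil(2+\varepsilon)L\rceil$, some choice gives $|A^{g_{1}}\cdots A^{g_{k}}|\geq\|\mu\|_{2}^{-2}\geq|G|/(1+\varepsilon)$, which gives (b).

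For (d), apply Theorem~\ref{th:many}(c) with parameter $\frac{\varepsilon}{2}$ and $k=\lceil(1+\frac{\varepsilon}{2})L\rceil$. If $N_{\varepsilon}$ is large, then $|A|\leq|G|^{1/(N_{\varepsilon}r)}$ is small enough and $k\leq(1+\varepsilon)L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:growth}]
We may assume that $|A|\geq 2$ and $\sqrt{b}+\varepsilon<1$. Put $\ell_{0}=1-\sqrt{b}-\frac{\varepsilon}{2}$, and let $g$ be uniform in $G$. By Cauchy-Schwarz, \eqref{eq:ltwo}, and \eqref{eq:frob},
\begin{equation*}
\E\frac{|B|}{|BA^{g}|}\leq\sum_{\chi}p_{\chi}\lambda_{A}(\chi), \ \ \ \ \ \text{where } p_{\chi}=\frac{|B|}{|G|}\chi(1)^{2}\lambda_{B}(\chi) \text{ and } \sum_{\chi}p_{\chi}=1.
\end{equation*}
If $\ell(\chi)\geq\ell_{0}$, then $\lambda_{A}(\chi)\leq|A|^{\varepsilon/4-\ell_{0}}$ by Proposition~\ref{pr:fourier}. If $\ell(\chi)<\ell_{0}$, then $p_{\chi}\leq|G|^{b-(1-\ell_{0})^{2}}\leq|G|^{-\varepsilon^{2}/4}$. When $r$ is large in terms of $\varepsilon$, the number of characters is at most $|G|^{\varepsilon^{2}/8}$. When $r$ is bounded, \eqref{eq:uniform} and Proposition~\ref{pr:basic}(a) give $\lambda_{A}(\chi)\leq|A|^{-1}+|G|^{-cc_{0}/(16r^{2})}$ for all $\chi\neq 1$, and we use the bound on $p_{\chi}$ for $\chi=1$ only. In both cases there is $c_{1}=c_{1}(\varepsilon)>0$ such that
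\begin{equation*}
|A|^{\ell_{0}-\varepsilon/2}\,\E\frac{|B|}{|BA^{g}|}\leq 2^{-\varepsilon/4}+2|G|^{\delta-c_{1}}.
\end{equation*}
For small $\delta$ the right-hand side is at most $1$, and the result follows.
\end{proof}

\begin{remark}\label{re:sharp}
The constant in Theorem~\ref{th:main}(d) is optimal by counting. For the other claims of optimality, let $G=\mathrm{SL}_{n}(2)$ and let $A$ be the class of transvections. Then $|A|=(2^{n}-1)(2^{n-1}-1)$ and $L=\frac{n}{2}+O(1)$. Every $x\in A^{k}$ has $\rk x\leq k$, so $|A^{k}|\leq 2^{4-(n-k)^{2}}|G|$ for $k\leq n$. To cover any fixed proportion of $G$ we thus need $k\geq 2L-O(1)$.

The irreducible character $\chi(x)=|\ker(1-x)|-2$ has degree $2^{n}-2$, and $\tchi=\frac{1}{2}-O(2^{-n})$ on $A$. So the constant $\frac{1}{2}$ in Theorem~\ref{th:char} is optimal. For even $k\leq 2n$, \eqref{eq:ltwo} also gives
\begin{equation*}
|G|\mu_{A}^{*k}(1)=|G|\|\mu_{A}^{*k/2}\|_{2}^{2}\geq(1-o(1))2^{2n-k}.
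\end{equation*}
This is unbounded for $k\leq(4-\varepsilon)L$, so the constant $4$ in Theorem~\ref{th:many}(a) is optimal. In particular, Theorem~\ref{th:main}(a) cannot be improved by showing that $\mu$ becomes pointwise close to uniform any sooner.
\end{remark}

\begin{remark}\label{re:alt}
The fast growth conjecture fails for $G=\mathrm{Alt}(n)$ and every $\varepsilon<\frac{1}{2}$. Fix $0<\delta<1$ and let $n$ be large. Let $A$ be the class of double transpositions, so that $|A|\sim n^{4}/8$. Put $j=2\lfloor\delta n/4\rfloor$, and let $B$ be the set of even permutations with at least $n-j$ cycles.

The number $e_{i}$ of permutations with $n-i$ cycles is the $i$-th elementary symmetric function of $1,\ldots,n-1$, so $(i+1)e_{i+1}\leq\binom{n}{2}e_{i}$. Hence
\begin{equation*}
|B|\leq\sum_{i\leq j}\frac{1}{i!}\binom{n}{2}^{i}=n^{j+o(n)}\leq|G|^{\delta}.
\end{equation*}
Every element of $BA\setminus B$ has exactly $n-j-2$ cycles, and $e_{j}\leq|B|$. For every $g\in G$ we then have
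\begin{equation*}
|BA^{g}|\leq|B|+e_{j+2}\leq\left(1+\frac{n^{4}}{4j^{2}}\right)|B|=O_{\delta}\big(|B||A|^{1/2}\big).
\end{equation*}
Since $A$ is normal, this also contradicts the alternating case of \cite[Thm.~1.1]{DMP24}. The Lie type case of that theorem, which is the one used in \cite{Don24}, is unaffected: it is contained in Theorem~\ref{th:growth}.
\end{remark}

\begin{thebibliography}{GLPS24}

\bibitem[BLST18]{BLST18}
R.~Bezrukavnikov, M.~W. Liebeck, A.~Shalev, and P.~H. Tiep.
\newblock Character bounds for finite groups of {L}ie type.
\newblock {\em Acta Math.}, 221(1):1--57, 2018.

\bibitem[DMP24]{DMP24}
D.~Dona, A.~Mar\'oti, and L.~Pyber.
\newblock Growth of products of subsets in finite simple groups.
\newblock {\em Bull. Lond. Math. Soc.}, 56(8):2704--2710, 2024.
\newblock Cited as in \texttt{arXiv:2401.12128}.

\bibitem[Don24]{Don24}
D.~Dona.
\newblock Writing finite simple groups of {L}ie type as products of subset conjugates.
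\newblock \texttt{arXiv:2409.11246}, 2024.

\bibitem[GH21]{GH21}
S.~Gurevich and R.~Howe.
\newblock Harmonic analysis on $\mathrm{GL}_{n}$ over finite fields.
\newblock \texttt{arXiv:2105.12369}, 2021.

\bibitem[GLPS24]{GLPS24}
N.~Gill, N.~Lifshitz, L.~Pyber, and E.~Szab\'o.
\newblock Initiating the proof of the {L}iebeck-{N}ikolov-{S}halev conjecture.
\newblock \texttt{arXiv:2408.07800}, 2024.

\bibitem[GLT24]{GLT24}
R.~M. Guralnick, M.~Larsen, and P.~H. Tiep.
\newblock Character levels and character bounds for finite classical groups.
\newblock {\em Invent. Math.}, 235:151--210, 2024.
\newblock Numbering as in \texttt{arXiv:1904.08070}.

\bibitem[Gow08]{Gow08}
W.~T. Gowers.
\newblock Quasirandom groups.
\newblock {\em Combin. Probab. Comput.}, 17(3):363--387, 2008.

\bibitem[GPS20]{GPS20}
N.~Gill, L.~Pyber, and E.~Szab\'o.
\newblock A generalization of a theorem of {R}odgers and {S}axl for simple groups of bounded rank.
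\newblock {\em Bull. Lond. Math. Soc.}, 52(3):464--471, 2020.

\bibitem[GPSS13]{GPSS13}
N.~Gill, L.~Pyber, I.~Short, and E.~Szab\'o.
\newblock On the product decomposition conjecture for finite simple groups.
\newblock {\em Groups Geom. Dyn.}, 7(4):867--882, 2013.

\bibitem[Hil92]{Hil92}
M.~Hildebrand.
\newblock Generating random elements in $\mathrm{SL}_{n}(\mathbb{F}_{q})$ by random transvections.
\newblock {\em J. Algebraic Combin.}, 1(2):133--150, 1992.

\bibitem[KL90]{KL90}
P.~Kleidman and M.~Liebeck.
\newblock {\em The subgroup structure of the finite classical groups}.
\newblock Cambridge University Press, Cambridge, 1990.

\bibitem[Lif24]{Lif24}
N.~Lifshitz.
\newblock Completing the proof of the {L}iebeck-{N}ikolov-{S}halev conjecture.
\newblock \texttt{arXiv:2408.10127}, 2024.

\bibitem[LNS12]{LNS12}
M.~W. Liebeck, N.~Nikolov, and A.~Shalev.
\newblock Product decompositions in finite simple groups.
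\newblock {\em Bull. Lond. Math. Soc.}, 44(3):469--472, 2012.

\bibitem[LS74]{LS74}
V.~Landazuri and G.~M. Seitz.
\newblock On the minimal degrees of projective representations of the finite {C}hevalley groups.
\newblock {\em J. Algebra}, 32:418--443, 1974.

\bibitem[LS01]{LS01}
M.~W. Liebeck and A.~Shalev.
\newblock Diameters of finite simple groups: sharp bounds and applications.
\newblock {\em Ann. of Math. (2)}, 154(2):383--406, 2001.

\bibitem[LS05]{LS05}
M.~W. Liebeck and A.~Shalev.
\newblock Character degrees and random walks in finite groups of {L}ie type.
\newblock {\em Proc. London Math. Soc. (3)}, 90(1):61--86, 2005.

\bibitem[LSS17]{LSS17}
M.~W. Liebeck, G.~Schul, and A.~Shalev.
\newblock Rapid growth in finite simple groups.
\newblock {\em Trans. Amer. Math. Soc.}, 369(12):8765--8779, 2017.

\bibitem[LT24]{LT24}
M.~Larsen and P.~H. Tiep.
\newblock Uniform character bounds for finite classical groups.
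\newblock {\em Ann. of Math. (2)}, 200(1):1--70, 2024.

\bibitem[MS74]{MS74}
G.~Marsaglia and G.~P.~H. Styan.
\newblock Equalities and inequalities for ranks of matrices.
\newblock {\em Linear and Multilinear Algebra}, 2:269--292, 1974.

\bibitem[NP11]{NP11}
N.~Nikolov and L.~Pyber.
\newblock Product decompositions of quasirandom groups and a {J}ordan type theorem.
\newblock {\em J. Eur. Math. Soc.}, 13(4):1063--1077, 2011.

\bibitem[OTT25]{OTT25}
S.~Olesker-Taylor, L.~Teyssier, and P.~Th\'evenin.
\newblock Sharp character bounds and cutoff for symmetric groups.
\newblock \texttt{arXiv:2503.12735}, 2025.

\bibitem[Wal63]{Wal63}
G.~E. Wall.
\newblock On the conjugacy classes in the unitary, symplectic and orthogonal groups.
\newblock {\em J. Aust. Math. Soc.}, 3(1):1--62, 1963.

\bibitem[War35]{War35}
E.~Warning.
\newblock Bemerkung zur vorstehenden {A}rbeit von {H}errn {C}hevalley.
\newblock {\em Abh. Math. Sem. Univ. Hamburg}, 11:76--83, 1935.

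\end{thebibliography}

\end{document}
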